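\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{conjecture}{Conjecture}
\numberwithin{equation}{section}

\begin{document}
\title[Constant vorticity waves and rotating hollow vortices]{Rigidity of constant vorticity waves and rotating hollow vortices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the overdetermined problem
$$\Delta\psi=4\ \mbox{ in }\Omega,\qquad \psi=0,\quad \partial_n\psi=\mathrm{const}\ \mbox{ on }\partial\Omega$$
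in unbounded plane domains with connected boundary, with no sign condition on $\psi$. It describes steady free boundary flows of constant vorticity without gravity. We prove two classification theorems. First, if $\Omega$ lies in a half-plane and $\nabla\psi$ grows subexponentially, then the boundary is a line or one of the explicit waves of Hur and Wheeler. No periodicity, symmetry or curvature bound is assumed, and the growth condition is sharp. In particular there are no solitary waves. Second, every uniformly rotating hollow vortex is circular or is one of the H-states of Crowdy, Nelson and Krishnamurthy.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Motivating questions}
We consider two uniqueness questions for the problem
\begin{equation}\label{main}
\Delta\psi=4\quad\mbox{in }\Omega,\qquad \psi=0,\quad \partial_n\psi=2c\quad\mbox{on }\Gamma .
\end{equation}
Throughout, $\Gamma$ is a smooth, connected, properly embedded curve in $\C$, and $\Omega$ is an unbounded component of $\C\setminus\Gamma$. The unit normal $n$ points into $\Omega$, $c$ is a real constant, and $\psi\in C^\infty(\overline\Omega)$.

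A solution is the stream function of a steady Euler flow of constant nonzero vorticity, for which $\Gamma$ is a streamline of constant speed. The value $4$ is a normalization.

\begin{question}\label{q1}
Suppose that $\Gamma$ is the surface of an infinitely deep fluid, and that the flow tends to a linear shear at great depth. Must $\Gamma$ be a line or a Hur--Wheeler wave? In particular, can there be solitary or asymmetric waves?
\end{question}

\begin{question}\label{q2}
Suppose that $\Gamma$ is closed and $\nabla(\psi-|z|^2)\to0$ at infinity. Must $\Gamma$ be a circle or an H-state?
\end{question}

Question \ref{q1} concerns travelling water waves without gravity or surface tension. Following numerical work of Dyachenko--Hur \cite{DH} and Hur--Vanden-Broeck \cite{HV}, Hur and Wheeler \cite{HW1} found an explicit family of periodic solutions. In \cite{HW2} they applied the implicit function theorem at these solutions to construct overhanging waves with weak gravity. That argument gives local uniqueness among symmetric waves of the same period. It says nothing about solutions far from the family.

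Question \ref{q2} concerns a hollow vortex rotating uniformly in an irrotational fluid. As in \cite{CNK}, the fluid inside $\Gamma$ is at rest in the rotating frame, so continuity of the pressure makes the relative speed constant on $\Gamma$. The relative stream function then solves \eqref{main}. Crowdy, Nelson and Krishnamurthy \cite{CNK} found an explicit branch of $k$-fold symmetric solutions for each $k\ge2$. They called them H-states, by analogy with the V-states among vortex patches. To our knowledge it was not known whether there are other solutions.

Both questions are also versions of Serrin's problem \cite{Se}, for which the known rigidity results in unbounded domains rely on a sign. Ros, Ruiz and Sicbaldi \cite{RRS} treat bounded positive solutions of general semilinear equations in plane domains with unbounded connected boundary. Building on \cite{CFM}, Hauswirth and Mira \cite{HM} recently classified the bands on which the overdetermined problem for $\Delta u+2=0$ has a positive solution. They suggest studying uniqueness of constant vorticity waves by complex analysis and integrable systems. In our setting $\psi$ is unbounded, and it changes sign in all the nontrivial examples.

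We show that both lists of known solutions are complete, under weaker hypotheses than those in the questions.

\subsection{Main results}
We write $\zeta=x+iy$ and $\HH=\{y>0\}$.

\begin{remark}\label{triv}
Problem \eqref{main} is invariant under rigid motions, and $\psi$ is determined by $\Omega$ and $c$; see Proposition \ref{rep}. For every $c$ there are solutions in $\{\im z>0\}$ and in $\{|z|>R\}$, namely
$$\psi=2(\im z)^2+2c\im z,\qquad \psi=|z|^2-R^2-2R(R-c)\log(|z|/R).$$
\end{remark}

\subsubsection{Results on waves}
We do not prescribe the behavior of the flow at infinity, but only restrict its growth.

\begin{theorem}\label{waves}
Let $\psi$ solve \eqref{main} with $\Gamma$ unbounded. Assume one of the following.
\begin{enumerate}
\item[(H1)] $\Omega$ lies in a half-plane, and $\log(1+|\nabla\psi|)=o(|z|)$ as $z\to\infty$.
\item[(H2)] $|\nabla\psi|\le C(1+|z|)^N$ for some $C,N$, and $z/|z|$ has no limit as $z\to\infty$ in $\C\setminus\Omega$.
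\end{enumerate}
Then either $\Omega$ is a half-plane or, up to a rigid motion, $\Omega=Z(\HH)$, where
\begin{equation}\label{HW}
Z(\zeta)=\zeta+\frac{4i}{k}\,\frac{ae^{ik\zeta}}{1+ae^{ik\zeta}},\qquad c=-\frac2k\,\frac{1+a^2}{1-a^2},
\end{equation}
for some $k>0$ and $0<a<1$. Conversely, \eqref{HW} gives a solution satisfying {\rm(H1)} and {\rm(H2)} whenever $Z$ is injective on $\overline\HH$.
\end{theorem}

The solutions \eqref{HW} are the Hur--Wheeler waves, drawn with the fluid above the surface. The following consequences answer Question \ref{q1}.

\begin{theorem}\label{answer}
Under the hypotheses of Theorem \ref{waves}:
\begin{enumerate}
\item $\Gamma$ is periodic and has an axis of symmetry.
\item If one end of $\Gamma$ is asymptotic to a line, then $\Gamma$ is that line. Thus there are no solitary waves or fronts.
\item If $c\ge0$, then $\Gamma$ is a line.
\item For given $c<0$ and $L>0$ there is, up to rigid motions, at most one non-flat wave of wavelength $L$. There is none if $L\ge\pi|c|$.
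\end{enumerate}
\end{theorem}

\subsubsection{Results on hollow vortices}

\begin{theorem}\label{vortex}
Let $\psi$ solve \eqref{main} with $\Gamma$ closed, and let $\nabla(\psi-|z|^2)=o(|z|)$ as $z\to\infty$. Then either $\Gamma$ is a circle or, up to a rigid motion, $\Omega$ is the image of $\{|w|>1\}$ under
\begin{equation}\label{Hstate}
f(w)=R\left(w+\frac{4k}{(k-1)^2}\,\frac{bw}{w^k+b}\right),\qquad\mbox{and}\qquad c=-\frac{2R}{k-1}\,\frac{1+ab}{1-b^2}.
\end{equation}
Here $k\ge2$ is an integer, $R>0$, $0<a<1$ and $b=\frac{k-1}{k+1}a$. Conversely, \eqref{Hstate} gives such a solution whenever $f$ is injective on $\{|w|\ge1\}$.
\end{theorem}

These are the H-states, so Question \ref{q2} has a positive answer. The converse statements in the two theorems are due to \cite{HW1} and \cite{CNK}. Remark \ref{sharp} shows that the hypotheses at infinity are sharp.

We comment on the proofs. The quadratic differential $\psi_{zz}\,dz^2$ is holomorphic in $\Omega$ and real along $\Gamma$. This is well known, see for example \cite{ABKT}, and conformal coordinates in which it is constant are used in \cite{CFM,HM}. We show that our hypotheses make it constant in the coordinate $\zeta$ of $\HH$, and that they force a bound on the curvature of $\Gamma$. The problem then becomes the boundary equation \eqref{be} below.

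The same equation governs the capillary waves of Crapper \cite{Cr} and the bubbles of Wegmann--Crowdy \cite{WC}; this coincidence is discussed in \cite{CNK,KTC}. For periodic capillary waves, Okamoto \cite{Ok} proved uniqueness under a positivity assumption, which is not available here. We instead attach to \eqref{be} a linear system with a spectral parameter. A conserved Hermitian form and the argument principle show that its Weyl function is rational of degree at most one.

In section 2 we derive the conformal representation and check the explicit solutions. In section 3 we solve the boundary equation and prove Theorem \ref{waves} and Theorem \ref{answer}. Theorem \ref{vortex} is proved in section 4, and section 5 discusses sharpness and what remains open.

\section{Conformal representation and explicit solutions}
If $\Gamma$ is unbounded, let $Z:\HH\to\Omega$ be a conformal map with $Z(\infty)=\infty$, and put $\eps=0$. If $\Gamma$ is closed, let $f:\{|w|>1\}\to\Omega$ be a conformal map with $f(\infty)=\infty$, and put $Z(\zeta)=f(e^{-i\zeta})$ and $\eps=1/2$.

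By the theorems of Carath\'eodory and Kellogg--Warschawski, $Z$ is smooth on $\overline\HH=\HH\cup\R$, and $Z'\neq0$ there. We write
$$h=\log Z'=\tau+i\theta,\qquad \rho=e^\tau .$$
On $\R$ a prime means $d/dx$. Thus $\theta'=-\tau_y$, the normal is $n=ie^{i\theta}$, and the curvature of $\Gamma$ is $\theta'/\rho$.

\begin{proposition}\label{rep}
If $\psi$ solves \eqref{main}, then $\varphi=\bar z-\psi_z$ is holomorphic in $\Omega$, and $\Phi=\varphi\circ Z$ satisfies
\begin{equation}\label{bc}
\Phi=\overline Z+ice^{-i\theta}\quad\mbox{on }\R .
\end{equation}
Conversely, let $\Phi$ be holomorphic in $\HH$, smooth on $\overline\HH$, and $2\pi$-periodic if $\Gamma$ is closed. If \eqref{bc} holds, then $\Phi$ arises in this way from a solution of \eqref{main}.
\end{proposition}

\begin{proof}
The equation says that $\psi_{z\bar z}=1$. The boundary conditions give $\psi_z=c\bar n=-ice^{-i\theta}$ on $\Gamma$. This proves the first claim.

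Conversely, the form $2\re((\bar z-\varphi)\,dz)$ is closed, and its restriction to $\Gamma$ vanishes by \eqref{bc}. So it has a primitive $\psi$ in $\Omega$ that vanishes on $\Gamma$, and this $\psi$ solves \eqref{main}.
\end{proof}

Put $q=\Phi'Z'$. Differentiating \eqref{bc} gives
\begin{equation}\label{qreal}
q=\rho^2+c\rho\,\theta'\quad\mbox{on }\R,
\end{equation}
so $q$ is real on $\R$. When $q$ is a constant $\gamma$, this is the boundary equation
\begin{equation}\label{be}
c\,\theta'=\frac\gamma\rho-\rho\quad\mbox{on }\R .
\end{equation}

\begin{remark}\label{zero}
If $q\equiv0$, then \eqref{qreal} shows that $c\ne0$ and that $\Gamma$ has constant curvature $-1/c$. So $\Gamma$ is a circle.
\end{remark}

The maps in \eqref{HW} and \eqref{Hstate} both have derivative of the form
\begin{equation}\label{form}
Z'=C_0\,e^{-2i\eps\zeta}\left(\frac{1-E}{1+\beta E}\right)^2,\qquad E=ae^{ik\zeta},\quad \beta=\frac{k-2\eps}{k+2\eps},
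\end{equation}
with $C_0=1$ and $C_0=-iR$, respectively.

\begin{proposition}\label{explicit}
Let $Z'$ be given by \eqref{form} with $k>2\eps$, $0<a<1$ and $|C_0|=R$. Put $b=\beta a$. Then \eqref{be} holds if and only if
$$c=-\frac{2R}{k-2\eps}\,\frac{1+ab}{1-b^2},\qquad \gamma=\frac{R^2}{\beta}\,\frac{1-a^2}{1-b^2}.$$
\end{proposition}

\begin{proof}
On $\R$ put $M_1=|1-E|^2$ and $M_2=|1+\beta E|^2$. Then $\beta M_1+M_2$ equals the constant $S=(1+\beta)(1+ab)$, and $\rho=RM_1/M_2$. Hence
\begin{align*}
\theta'&=-2\eps-\frac{k(1-a^2)}{M_1}+\frac{k(1-b^2)}{M_2},\\
\frac\gamma\rho-\rho&=\frac\gamma R\left(\frac S{M_1}-\beta\right)-\frac R\beta\left(\frac S{M_2}-1\right).
\end{align*}
The functions $1$, $1/M_1$, $1/M_2$ are linearly independent. Comparing the coefficients of the last two gives the stated values of $c$ and $\gamma$. With these values,
$$\frac R\beta-\frac{\gamma\beta}R=-ck\,\frac{1-\beta}{1+\beta}=-2\eps c,$$
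so the constant terms agree as well.
\end{proof}

This gives the converse statements in Theorems \ref{waves} and \ref{vortex}. Indeed, by \eqref{be} a suitable primitive $\Phi$ of $\gamma/Z'$ satisfies \eqref{bc}. For \eqref{HW}, both $Z-\zeta$ and $\Phi-\zeta$ are bounded. For \eqref{Hstate}, $\Phi'$ is a power series in $e^{i\zeta}$ without constant term, so $\Phi$ is periodic and bounded. In either case Proposition \ref{rep} gives a solution with the required growth.

\section{Proof of Theorem \ref{waves} and Theorem \ref{answer}}
We first solve \eqref{be} under uniform bounds, for both values of $\eps$. We then derive these bounds from (H1) or (H2).

The Jost solutions and the factorization used below are standard in scattering theory, see \cite{DT}. The conserved form in Step 2 is in the spirit of Sklyanin's integrable boundary conditions \cite{Sk}.

\begin{proposition}\label{rigid}
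Let $\eps\in\{0,\frac12\}$, $\gamma>0$ and $c\neq0$. Suppose that \eqref{be} holds and that $g=h+2i\eps\zeta$ satisfies
\begin{equation}\label{decay}
|g'|\le C(1+y)^{-2},\qquad |g''|+\eps|g'|\le C(1+y)^{-3}\qquad\mbox{in }\overline\HH .
\end{equation}
Then either $g$ is constant, or $Z'$ has the form \eqref{form} with $k>0$ and $a\in\C$, $0<|a|<1$.
\end{proposition}

\begin{proof}
By \eqref{decay}, $g$ is bounded and tends uniformly to a constant as $y\to\infty$. In particular $\rho$ and $1/\rho$ are bounded on $\R$. Let $\Pi=\{\re\lambda>0\}$.

\medskip
\emph{Step 1: the linear system.} Put
$$s=\frac{h'}2=\frac{g'}2-i\eps,\qquad V_1=s^2+\eps^2-s',\qquad V_2=s^2+\eps^2+s'.$$
Then $|V_j|\le C(1+y)^{-3}$. For $\lambda\in\overline\Pi$ consider the Volterra equations
\begin{equation}\label{volt}
u_j(\zeta,\lambda)=1-\int_0^\infty K_\lambda(t)\,V_j(\zeta+it)\,u_j(\zeta+it,\lambda)\,dt,\qquad K_\lambda(t)=\frac{1-e^{-2\lambda t}}{2\lambda}.
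\end{equation}
We have $|K_\lambda(t)|\le\min(t,1/|\lambda|)$, so the $l$-th term of the iteration series is at most $(C/(1+y))^l/l!$. The solutions therefore have these properties:
\begin{itemize}
\item $u_j$ is bounded and continuous on $\overline\HH\times\overline\Pi$, holomorphic in $\zeta\in\HH$ and in $\lambda\in\Pi$;
\item $\lambda\mapsto u_j(\cdot,\lambda)$ is continuous in the supremum norm;
\item $u_j\to1$ uniformly as $y+|\lambda|\to\infty$.
\end{itemize}
Also $u_j'=-i\int_0^\infty e^{-2\lambda t}(V_ju_j)(\zeta+it)\,dt$. This is continuous on $\overline\HH\times\overline\Pi$ and tends to $0$ as $y\to\infty$.

The function $Y_j=e^{i\lambda\zeta}u_j$ solves $Y''=(V_j-\lambda^2)Y$. For $\lambda\in\Pi$, any solution for which $e^{-i\lambda\zeta}Y$ tends to a finite limit $\alpha$ as $y\to\infty$ equals $\alpha Y_j$, because $e^{-i\lambda\zeta}Y$ satisfies \eqref{volt} with $\alpha$ in place of $1$.

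The two equations can be written as
$$(\partial-s)(\partial+s)Y_1=(\eps^2-\lambda^2)Y_1,\qquad (\partial+s)(\partial-s)Y_2=(\eps^2-\lambda^2)Y_2 .$$
So $(\partial+s)Y_1$ solves the second equation, and $(\partial-s)Y_2$ solves the first. Comparing limits as $y\to\infty$ gives
\begin{equation}\label{sys}
Y_1'=-sY_1+i(\lambda-\eps)Y_2,\qquad Y_2'=sY_2+i(\lambda+\eps)Y_1 .
\end{equation}
By continuity this holds on $\overline\HH\times\overline\Pi$.

\medskip
\emph{Step 2: a conserved form.} Let $\lambda\in i\R$ and $\mu=\lambda+\eps$, so that $\lambda-\eps=-\bar\mu$. On $\R$ we have $2s=\tau'+i\theta'$. With $X=\mu Y_1\overline{Y_2}$, system \eqref{sys} gives
$$(\rho|Y_1|^2)'=-2\rho\im X,\qquad (\rho^{-1}|Y_2|^2)'=-2\rho^{-1}\im X,\qquad (\re X)'=\theta'\im X .$$
By \eqref{be}, the quantity $\gamma\rho^{-1}|Y_2|^2-\rho|Y_1|^2+2c\re X$ is therefore constant on $\R$.

If $\lambda\ne0$, then $Y_1$ and $Y_2$ decay exponentially at one end of $\R$, so this constant is zero. The case $\lambda=0$ follows by continuity. Thus
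\begin{equation}\label{null}
\frac\gamma\rho|u_2|^2-\rho|u_1|^2+2c\re\big((\lambda+\eps)u_1\overline{u_2}\big)=0\qquad(\zeta\in\R,\ \lambda\in i\R).
\end{equation}

\medskip
\emph{Step 3: the functions $u_j$ have no zeros.} Choose $\Lambda$ so that $|u_j-1|\le1/2$ whenever $y\ge\Lambda$ or $|\lambda|\ge\Lambda$. Let $J$ be the segment $[-i\Lambda,i\Lambda]$.

For $\lambda\in J$, the vector $(u_1,u_2)$ solves a linear system with uniformly bounded coefficients. Gronwall's inequality on vertical segments shows that $|u_1|+|u_2|$ has a positive lower bound on $\R\times J$. By \eqref{null}, each of $|u_1|$ and $|u_2|$ is at most a constant times the other on this set. Hence $|u_j|\ge\delta$ on $\R\times J$ for some $\delta\in(0,1/2)$.

The set of $\lambda\in J$ for which $\inf_{\HH}|u_j(\cdot,\lambda)|\ge\delta$ is closed and contains $i\Lambda$. It is also open. Indeed, for nearby $\lambda$ the function $1/u_j$ is bounded and holomorphic in $\HH$, so its modulus is at most $1/\delta$ by the maximum principle. Hence this set is all of $J$, and $u_j\neq0$ on $\overline\HH\times i\R$.

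By the argument principle, the number of zeros of $u_j(\zeta,\cdot)$ in $\Pi$ is now independent of $\zeta\in\overline\HH$. It is zero for $y\ge\Lambda$. So $u_j\ne0$ on $\overline\HH\times\overline\Pi$.

\medskip
\emph{Step 4: the Weyl function.} Put $m=u_2/u_1$. By \eqref{sys},
\begin{equation}\label{ric}
m'=i(\lambda+\eps)+2sm-i(\lambda-\eps)m^2 .
\end{equation}
Fix $x\in\R$. As a function of $\lambda$, $m$ is holomorphic in $\Pi$, continuous and zero-free on $\overline\Pi$, and tends to $1$ at infinity. Set
$$A=\frac{c\rho(x)}\gamma,\qquad D(\lambda)=m+A(\lambda+\eps),\qquad \ell=\sqrt{\eps^2+\gamma/c^2}>\eps .$$
On $i\R$, identity \eqref{null} reads $|m|^2+2A\re((\lambda+\eps)\bar m)=\rho^2/\gamma$. Therefore
\begin{equation}\label{two}
|D|=|A|\,|\lambda+\ell|,\qquad \re(D\bar m)=\frac12\Big(|m|^2+\frac{\rho^2}\gamma\Big)>0\qquad\mbox{on }i\R .
\end{equation}

We count the zeros of $D/m$ in a large half-disc of $\Pi$. Since $D/m\sim A\lambda$ at infinity, its argument increases by $\pi+o(1)$ along the semicircle. Along the diameter, traversed downwards, $D/m$ stays in the right half-plane by \eqref{two}. So its argument changes there by $-\pi\operatorname{sign}A+o(1)$. Thus $D$ has no zero in $\Pi$ if $c>0$, and exactly one simple zero if $c<0$.

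By \eqref{two}, the function $D/(A(\lambda+\ell))$ has modulus $1$ on $i\R$, and it tends to $1$ at infinity. It is therefore the Blaschke product formed with these zeros.

If $c>0$, we get $D=A(\lambda+\ell)$. Then $m$ does not depend on $\lambda$, so $m\equiv1$. Now \eqref{ric} gives $s=-i\eps$ on $\R$, and $g$ is constant.

If $c<0$, denote the zero by $\bar p$. Then $D=A(\lambda+\ell)(\lambda-\bar p)/(\lambda+p)$. Since $m\to1$, we obtain
\begin{equation}\label{mob}
m=\frac{\lambda+r}{\lambda+p},\qquad 2\re p=\ell-\eps-\frac1A>\ell-\eps,
\end{equation}
where $r=-A(\ell\bar p+\eps p)$. The zero is simple, so $p$ and $r$ are $C^1$ functions of $x$.

\medskip
\emph{Step 5: integration.} Let $c<0$, let $g$ be non-constant, and put $d=r-p$. Insert \eqref{mob} in \eqref{ric}. Letting $\lambda\to\infty$ gives $d=\eps-is=-ig'/2$. In particular $d$ does not vanish on any interval.

Multiply \eqref{ric} by $(\lambda+p)^2$ and evaluate the resulting polynomial identity at $\lambda=-p$ and $\lambda=-r$. After cancelling $d$ we find
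$$p'=-i(p+\eps)d,\qquad r'=i(r-\eps)d .$$
So $(p+\eps)(r-\eps)$ is a constant $C_1$. The first equation then gives
\begin{equation}\label{pode}
p+\eps=C_2e^{-g/2},\qquad p'=i(p^2-\eps^2-C_1),
\end{equation}
with a constant $C_2\neq0$.

The first formula extends $p$ to a bounded holomorphic function in $\HH$, which has a limit $\nu$ as $y\to\infty$. The second formula persists in $\HH$, and so $\nu^2=\eps^2+C_1$. By \eqref{mob} and the maximum principle, $\re p\ge(\ell-\eps)/2$ in $\HH$. In particular $\re\nu>0$.

The function $E=(p-\nu)/(p+\nu)$ is bounded, non-constant, and satisfies $E'=2i\nu E$. Hence $\nu$ is real, and $E=ae^{ik\zeta}$ with $k=2\nu>0$ and $a\ne0$. Since $\re p>0$ on $\R$, we have $|a|<1$. Finally
$$Z'=\frac{C_2^2\,e^{-2i\eps\zeta}}{(p+\eps)^2},\qquad p+\eps=(\nu+\eps)\frac{1+\beta E}{1-E},$$
which is \eqref{form}.
\end{proof}

We turn to the bounds. A holomorphic function $F$ in $\HH$ will be called \emph{tempered} if $|F|\le C((1+|\zeta|)^2/y)^N$ for some $C$ and $N$. It will be called \emph{moderate} if
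$$\sup\{y\log^+|F(\zeta)|:\ \zeta\in\HH,\ |\zeta|\le R\}=o(R^2),\qquad R\to\infty .$$
Tempered functions are moderate. Both classes are closed under sums and products and, by Cauchy's estimate on discs of radius $y/2$, under differentiation. For an entire function $F$ we write $F^*(\zeta)=\overline{F(\bar\zeta)}$.

\begin{lemma}\label{poly}
Let $F$ be entire. If $F$ is tempered and $F^*$ is moderate in $\HH$, then $F$ is a polynomial.
\end{lemma}

\begin{proof}
We use a special case of Domar's theorem \cite{Do}: the subharmonic functions $v$ in the unit disc with $v\le1/|y|$ are uniformly bounded above on $|\zeta|\le1/2$.

By hypothesis, $\log^+|F(R\zeta)|\le o(R)/|y|$ in the unit disc. So $\log^+|F|=o(R)$ on $|\zeta|\le R/2$, which means that $F$ has minimal exponential type. Since $F$ has polynomial growth on the line $y=1$, it is a polynomial by the Phragm\'en--Lindel\"of theorem.
\end{proof}

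\begin{lemma}\label{norm}
Under the hypotheses of Theorem \ref{waves}, after a rotation of the $z$-plane and a dilation of $\zeta$ we have
\begin{equation}\label{asym}
q\equiv1,\qquad |Z'-1|+|1/Z'-1|\le C/y\quad\mbox{in }\HH .
\end{equation}
If $c=0$, then $Z'\equiv1$.
\end{lemma}

\begin{proof}
By Koebe's growth theorem, $Z$ is tempered. Under (H2), so is $\Phi=\overline Z-\psi_z\circ Z$. Under (H1), $Z$ maps into a half-plane, so $|Z|\le C(1+|\zeta|^2)/y$. Moreover $\log^+|\Phi|\le\delta|Z|+C_\delta$ for every $\delta>0$. In both cases $\Phi$ is moderate.

Let $B$ be the Poisson integral of the bounded function $ice^{i\theta}$, so that $|\nabla B|\le C/y$. By \eqref{bc}, the harmonic function $U=Z-\overline\Phi-B$ vanishes on $\R$. Extend it to $\C$ by $U(\bar\zeta)=-U(\zeta)$. Then $P=U_\zeta$ is entire, and $U_{\bar\zeta}(\zeta)=-P(\bar\zeta)$. Hence
\begin{equation}\label{PP}
Z'=P+B_\zeta,\qquad \Phi'=P^*-\overline{B_{\bar\zeta}}\qquad\mbox{in }\HH .
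\end{equation}
By Lemma \ref{poly}, $P$ is a polynomial.

Suppose that $P$ has degree $l-1\ge1$. By \eqref{PP}, $R^{-l}Z(R\zeta)\to\alpha\zeta^l$ locally uniformly in $\HH$ as $R\to\infty$, where $\alpha\ne0$. Take any points $z_j\notin\Omega$ with $z_j\to\infty$ and $z_j/|z_j|\to\omega$. The functions
$$\frac{Z(|z_j|^{1/l}\zeta)-z_j}{|z_j|}$$
have no zeros in $\HH$. By Hurwitz's theorem, neither does their limit $\alpha\zeta^l-\omega$. Since $\zeta^l$ takes every value outside $[0,\infty)$ in $\HH$, we get $\omega=\alpha/|\alpha|$. So $z/|z|$ has a limit in $\C\setminus\Omega$, contrary to both (H1) and (H2).

Thus $P$ is constant. By \eqref{qreal}, $q$ extends to an entire function with $q^*=q$. By \eqref{PP} and Lemma \ref{poly} it is a polynomial, and $q(iy)\to|P|^2$. So $q\equiv|P|^2$. Since $\Gamma$ is unbounded, Remark \ref{zero} gives $P\ne0$.

After the rotation and dilation we have $P=1$. Then $\Phi'=1/Z'$, and \eqref{PP} gives \eqref{asym}. If $c=0$, then $B=0$ and $Z'\equiv1$.
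\end{proof}

The next lemma contains the curvature bound. It combines the method of Brezis--Merle \cite{BM} with a quadratic relation between concentrated masses, like the one known for the sinh-Poisson equation \cite{OS}.

\begin{lemma}\label{bound}
In the situation of Lemma \ref{norm}, let $c\ne0$. Then \eqref{decay} holds with $\eps=0$.
\end{lemma}

\begin{proof}
Choose the branch of $h$ that tends to $0$ as $y\to\infty$. By \eqref{asym}, $h=O(1/y)$ for large $y$. Cauchy's estimates then give \eqref{decay} for large $y$. In all of $\HH$ we have
\begin{equation}\label{rough}
|\tau|\le\log(1+C/y),\qquad |h'|\le3/y,
\end{equation}
the first by \eqref{asym} and the second because $Z$ is univalent. It remains to bound $h'$ and $h''$ near $\R$.

\medskip
\emph{Step 1: integral bounds.} Put $\sigma=e^\tau+e^{-\tau}$ on $\R$. By \eqref{be} with $\gamma=1$, we have $|c\theta'|\le\sigma$. The function
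$$F(\zeta)=\frac{ic}2\int_0^\infty h'(\zeta+it)^2\,dt$$
satisfies $F'=-\frac c2h'^2$. On $\R$ this gives $(\im F)'=-c\tau'\theta'=\sigma'$. After adding a constant to $F$, we have $\im F=\sigma$ on $\R$ and $|F|\le C(1+1/y)$ in $\HH$.

Take $\chi\in C_c^\infty(\R)$ with $\chi\ge0$ and $\chi=1$ on $[-1,1]$. Put $\tilde\chi=(\chi(x)+iy\chi'(x))\chi(y)$, so that $\tilde\chi_{\bar\zeta}=O(y)$. By Stokes' formula,
$$\Big|\int_\R F(x_0+x)\chi(x)\,dx\Big|\le2\iint_\HH|F(x_0+\zeta)|\,|\tilde\chi_{\bar\zeta}|\,dx\,dy\le C$$
for every $x_0\in\R$. Taking imaginary parts gives
\begin{equation}\label{mass}
\sup_{x_0\in\R}\int_{x_0-1}^{x_0+1}\sigma\,dx<\infty .
\end{equation}

We claim that $\im F$ and $\im h'$ are the Poisson integrals of $\sigma$ and $\theta'$. In each case the difference is harmonic, vanishes on $\R$, and is $O(1+1/y)$. Reflect it across $\R$ and apply Lemma \ref{poly} to its $\zeta$-derivative. This shows that the difference is a polynomial. It is bounded for $y\ge1$ and vanishes on $\R$, so it is zero. Differentiating the two Poisson formulas, we obtain
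\begin{equation}\label{cauchy}
-\frac c2h'(\zeta)^2=\frac1\pi\int_\R\frac{e^{\tau(t)}+e^{-\tau(t)}}{(t-\zeta)^2}\,dt,\qquad
c\,h''(\zeta)=\frac1\pi\int_\R\frac{e^{-\tau(t)}-e^{\tau(t)}}{(t-\zeta)^2}\,dt .
\end{equation}

\medskip
\emph{Step 2: no concentration.} We claim that
\begin{equation}\label{noconc}
\sup_{x_0\in\R}\int_{x_0-\delta}^{x_0+\delta}\sigma\,dx\to0\qquad\mbox{as }\delta\to0 .
\end{equation}
Suppose not. By \eqref{rough} and \eqref{mass}, we can find points $x_j$ such that $h(\cdot+x_j)\to h_\infty$ locally uniformly in $\HH$, and $e^{\pm\tau(t+x_j)}dt$ converge weakly to measures whose atoms $m_\pm$ at $0$ satisfy $m_++m_->0$.

By \eqref{mass}, the identities \eqref{cauchy} pass to the limit. Multiply them by $\zeta^2$ and let $\zeta=iy\to0$. The second identity gives
$$\zeta^2h_\infty''\to\alpha:=\frac{m_--m_+}{\pi c}.$$
Integrating in $y$, we get $\zeta h_\infty'\to-\alpha$ and $\re h_\infty(iy)=(\alpha+o(1))\log(1/y)$. So $|\alpha|\le1$ by \eqref{rough}. The first identity now gives
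$$|c\alpha|\le\frac{m_++m_-}\pi=-\frac{c\alpha^2}2\le\frac{|c\alpha|}2 .$$
Hence $\alpha=0$ and $m_++m_-=0$, a contradiction.

\medskip
\emph{Step 3: pointwise bounds.} Integrating the Poisson formula for $\im h'=-\tau_y$ over $0<y<1$ gives
$$\tau(x)=\tau(x+i)+\frac1{2\pi}\int_\R\log\Big(1+\frac1{(x-t)^2}\Big)\theta'(t)\,dt .$$
By \eqref{noconc}, we can fix $\delta<1/2$ so that $\int_I|\theta'|\le\pi/4$ for every interval $I=[x_0-\delta,x_0+\delta]$. By \eqref{rough} and \eqref{mass}, for $|x-x_0|\le\delta/2$ we have
\begin{equation}\label{logk}
|\tau(x)|\le C+\frac1\pi\int_I\log\frac1{|x-t|}\,|\theta'(t)|\,dt,
\end{equation}
with $C$ independent of $x_0$.

By Jensen's inequality, $e^{2|\tau(x)|}$ is at most a constant times the average of $|x-t|^{-1/2}$ with respect to $|\theta'(t)|\,dt$ on $I$. (If this measure is zero, \eqref{logk} already bounds $\tau$.) Integrating in $x$ and using \eqref{be}, we see that $\theta'$ is uniformly bounded in $L^2$ on unit intervals. Then \eqref{logk} and the Cauchy--Schwarz inequality bound $\tau$ on $\R$.

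It follows that $\theta'$ is bounded, hence so is its Poisson integral $-\tau_y$. With \eqref{rough}, this bounds $\tau$ in $\overline\HH$. Thus $\tau$ is a bounded harmonic function with $c\tau_y=e^\tau-e^{-\tau}$ on $\R$. The local $L^p$ and Schauder estimates for the Neumann problem bound all its derivatives uniformly.
\end{proof}

\begin{proof}[Proof of Theorem \ref{waves}]
Normalize as in Lemma \ref{norm}. If $c=0$, then $Z'\equiv1$ and $\Omega$ is a half-plane.

If $c\neq0$, Lemma \ref{bound} allows us to apply Proposition \ref{rigid} with $\eps=0$ and $\gamma=1$. Either $Z'\equiv1$, or \eqref{form} holds with $\beta=1$ and, by \eqref{asym}, $C_0=1$. In the latter case a real translation of $\zeta$ makes $a>0$. Integration gives the map \eqref{HW}, and Proposition \ref{explicit} gives the value of $c$. The converse was proved in section 2.
\end{proof}

\begin{proof}[Proof of Theorem \ref{answer}]
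The map \eqref{HW} satisfies $Z(\zeta+2\pi/k)=Z(\zeta)+2\pi/k$ and $Z(-\bar\zeta)=-\overline{Z(\zeta)}$. This proves (1). A periodic curve asymptotic to a line is contained in that line, which proves (2). Statement (3) holds because $c<0$ in \eqref{HW}. Finally, the wavelength is
$$\frac{2\pi}k=\pi|c|\,\frac{1-a^2}{1+a^2},$$
which is strictly decreasing in $a$. This proves (4).
\end{proof}

\section{Proof of Theorem \ref{vortex}}
For a closed curve the constant $\gamma$ can be negative, and then Proposition \ref{rigid} does not apply. For this case we use Payne's bound for the first nonzero Steklov eigenvalue \cite{Pa}. It states that if $G$ is a smooth bounded convex plane domain whose boundary has curvature at least $\kappa_0>0$, then
\begin{equation}\label{payne}
\int_G|\nabla v|^2\ge\kappa_0\int_{\partial G}v^2\qquad\mbox{for all }v\in H^1(G)\mbox{ with }\int_{\partial G}v=0 .
\end{equation}

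\begin{lemma}\label{neg}
Let $\Gamma$ be closed, $\varphi$ bounded, and $q\equiv\gamma<0$. Then $\Gamma$ is a circle.
\end{lemma}

\begin{proof}
By \eqref{be} we have $c\theta'<0$. Since $\int_0^{2\pi}\theta'\,dx=-2\pi$, it follows that $c>0$ and $\theta'<0$.

Regard $\Phi$ as a holomorphic function of $\xi=e^{i\zeta}$ in the unit disc. Its derivative is $\gamma/f'(1/\xi)$, which has no zeros. The tangent angle $\pi-\theta$ of its boundary curve increases strictly, by $2\pi$ in total. So $\Phi$ maps the disc conformally onto a convex domain $G$. The length element of $\partial G$ is $(|\gamma|/\rho)\,dx$, and its curvature is
$$-\frac{\rho\,\theta'}{|\gamma|}=\frac1c\Big(1+\frac{\rho^2}{|\gamma|}\Big)>\frac1c .$$

The function $v=\tau_x$ is harmonic in the $\xi$-disc and has mean zero on the circle. Differentiating \eqref{be}, we find that its outer normal derivative is
$$-v_y=Wv,\qquad W=\frac1c\Big(\frac{|\gamma|}\rho-\rho\Big)<\frac1c\,\frac{|\gamma|}\rho .$$
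Suppose that $v\not\equiv0$. Then $v$ changes sign on the circle. Choose $t>0$ so that $\tilde v=v^+-tv^-$ satisfies $\int_0^{2\pi}\tilde v\rho^{-1}dx=0$. Green's formula, applied to $v^+$ and $v^-$ separately, gives
$$\int_{|\xi|<1}|\nabla\tilde v|^2=\int_0^{2\pi}W\tilde v^2\,dx<\frac1c\int_0^{2\pi}\tilde v^2\,\frac{|\gamma|}\rho\,dx .$$
Transplanted to $G$, this contradicts \eqref{payne}. So $|f'|$ is constant on the unit circle. Since $f'$ has no zeros, it is constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{vortex}]
The hypothesis says that $\varphi=o(|z|)$. Hence $\varphi=\varphi_0+\gamma/z+O(z^{-2})$ at infinity, for some constants $\varphi_0$ and $\gamma$. The function $q=\varphi'(Z)Z'^2$ is $2\pi$-periodic and tends to $\gamma$ as $y\to\infty$. It is real on $\R$ by \eqref{qreal}. So $q\equiv\gamma\in\R$.

If $\gamma\le0$, then $\Gamma$ is a circle by Remark \ref{zero} and Lemma \ref{neg}. If $c=0$, then $|f'|^2=\gamma$ on the unit circle, and again $\Gamma$ is a circle.

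Let $\gamma>0$ and $c\neq0$. The function $g=\log(-if'(e^{-i\zeta}))$ is holomorphic in $e^{i\zeta}$ in the unit disc and smooth up to the boundary. Its $\zeta$-derivatives are therefore $O(e^{-y})$, and Proposition \ref{rigid} applies with $\eps=1/2$. If $g$ is constant, then $\Gamma$ is a circle.

Otherwise \eqref{form} holds, and periodicity forces $k$ to be an integer. After rotations of $w$ and $z$,
$$f'(w)=R\left(\frac{1-aw^{-k}}{1+bw^{-k}}\right)^2,\qquad 0<a<1,\quad b=\frac{k-1}{k+1}a .$$
For $k=1$ the coefficient of $1/w$ is $-2aR\ne0$, which is impossible for a derivative. So $k\ge2$. Integration gives the map \eqref{Hstate}, and Proposition \ref{explicit} gives the value of $c$. The converse was proved in section 2.
\end{proof}

\section{Further remarks}
\begin{remark}\label{sharp}
If the map $Z$ is entire, then $\Phi=Z^*$ satisfies \eqref{bc} with $c=0$, and Proposition \ref{rep} gives a solution. Three choices show that our hypotheses are sharp.
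\begin{enumerate}
\item For $Z=\zeta+\frac12e^{i\zeta}$, the domain lies in a half-plane and $|\nabla\psi|\le Ce^{|z|}$. So $o(|z|)$ cannot be replaced by $O(|z|)$ in {\rm(H1)}.
\item For $Z=(\zeta+i)^2$, the domain is the exterior of a parabola and $\nabla\psi=O(|z|)$. So the condition on $\C\setminus\Omega$ cannot be dropped from {\rm(H2)}.
\item For $f=2w+1/w$, the domain is the exterior of an ellipse and $\nabla\psi=O(|z|)$. So $o(|z|)$ cannot be replaced by $O(|z|)$ in Theorem \ref{vortex}.
\end{enumerate}
\end{remark}

The last two examples are among the null quadrature domains classified by Sakai \cite{Sa}. For unbounded $\Gamma$ and polynomial growth, the proof of Lemma \ref{norm} leaves only one case outside Theorem \ref{waves}, namely $\deg P=1$. Higher degrees are impossible, because $\zeta^l$ takes every nonzero value in $\HH$ when $l\ge3$. The remaining case describes a semi-infinite cavity in a shear flow. We expect that it also occurs with nonzero boundary speed.

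\begin{conjecture}
For every $c>0$, problem \eqref{main} has a solution with $\nabla\psi=O(|z|)$ for which $\C\setminus\Omega$ is an unbounded convex set other than a half-plane.
\end{conjecture}

Our method does not cover water of finite depth, since $\psi_{zz}\,dz^2$ need not be real along a rigid bed. We do not know how to classify the waves in that case.

\end{document}
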